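# Every top-dimensional face of the Thurston norm ball is represented by a pseudo-Anosov flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a top-dimensional face of the Thurston norm ball of a closed oriented hyperbolic 3-manifold. We construct a quasigeodesic pseudo-Anosov flow to which every taut surface over $F$ is almost transverse, up to isotopy. In particular the flow dynamically represents $F$. This extends Fried's theorem from fibered faces to all top-dimensional faces. The proof does not use the unpublished Gabai–Mosher construction, and it recovers their existence theorem for taut surfaces.

## 1. Introduction

Throughout, $M$ is a closed connected oriented hyperbolic 3-manifold and $x$ is the Thurston norm on $H_2(M;\mathbb R)$ [Th]. Surfaces in $M$ are closed, embedded and cooriented. A surface is *taut* if it minimizes $\chi_-$ in its class and no union of its components is null-homologous. It is *almost transverse* to a pseudo-Anosov flow $\Psi$ if it is positively transverse to a dynamic blowup of $\Psi$ [LMT, §3].

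Let $C(\Psi)$ be the cone of classes that are nonnegative on all closed orbits. The flow *dynamically represents* a face $F$ of the unit ball if $C(\Psi)=\mathbb R_{\ge0}F$.

### Previous results

- Fried [Fr] proved that every fibered face is dynamically represented.
- Mosher [Mo92] proved that each integral class in $C(\Psi)$ has an almost transverse representative, whose norm is computed by the Euler class $e_\Psi$. If $\Psi$ has no perfect fits, then $C(\Psi)$ is the cone over a whole, possibly empty, face. He showed by example that this fails in general.
- Landry, Minsky and Taylor [LMT] proved that if $\Psi$ has no perfect fits, then every taut surface with class in $C(\Psi)$ is almost transverse to $\Psi$ up to isotopy.
- A construction of Gabai and Mosher gives a pseudo-Anosov flow almost transverse to one given finite depth foliation, and hence to one given taut surface. It is partly written in [Mo96] and is being completed by Landry and Tsang [LT]. The resulting flow need not represent a face.

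Whether non-fibered faces are always dynamically represented has remained open [Pa, Question 1]. We answer this for top-dimensional faces.

**Theorem A.** *Let $F$ be a top-dimensional face of the Thurston norm ball of $M$. There is a quasigeodesic pseudo-Anosov flow $\Psi_F$ on $M$ such that every taut surface with class in $\mathbb R_{\ge0}F$ is isotopic to a surface almost transverse to $\Psi_F$. The flow $\Psi_F$ dynamically represents $F$.*

The blowup may depend on the surface, but the flow does not. With Mosher's results this gives the following.

**Corollary.**

1. *A family of taut surfaces admits a single pseudo-Anosov flow to which each member is almost transverse, up to isotopy, if and only if their classes lie over a common face.*
2. *Every taut surface in $M$ is almost transverse, up to isotopy, to one of the finitely many flows $\Psi_F$, and $x=\max_F(-e_{\Psi_F})$.*

For closed hyperbolic manifolds, part 2 proves Mosher's conjecture that finitely many pseudo-Anosov flows compute the norm (see [Mo96], [LT]). That finiteness statement would also follow from a completed Gabai–Mosher construction and the recent finiteness theorem of Gabai and Li [GL]. That route does not produce a flow representing a face.

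We also characterize almost transverse surfaces intrinsically for quasigeodesic flows, perfect fits allowed. The characterization in [LMT, Theorem B] uses an auxiliary link.

**Theorem B.** *Let $\Psi$ be a quasigeodesic pseudo-Anosov flow on $M$, and let $S$ be a surface with quasi-Fuchsian components. Then $S$ is isotopic to an almost transverse surface if and only if no lifted orbit runs from the open disc at infinity on the positive side of a lift of a component of $S$ to the open disc on its negative side.*

The main external inputs are [LMT], Gabai's sutured hierarchies [Ga], and the straightening theorem from the preprint of Frankel and Landry [FL], stated below. Frankel and Landry suggested that their theorem might give an alternative route to the Gabai–Mosher existence theorem, and Sections 4 and 5 supply one. We do not treat manifolds with boundary or prescribed foliations, and our flows may have perfect fits.

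To prove Theorem A we cut $M$ along a maximal system $S$ of taut surfaces over $F$. Every other taut surface over $F$ is assembled from subsurfaces of $S$ and annuli (§7). For a pseudo-Anosov flow, the criterion of Theorem B can be checked one annulus at a time (§6). We build a quasigeodesic flow that passes all these checks, and straighten it (§8).

## 2. Quasigeodesic flows and shadows

Write $\Gamma=\pi_1M$ and $S^2=\partial\mathbb H^3$. For quasiconvex subgroups, limit sets satisfy $\Lambda(H)\cap\Lambda(H')=\Lambda(H\cap H')$. In particular, if $g\ne1$ has a fixed point in $\Lambda(H)$, then a power of $g$ lies in $H$.

A surface is *quasi-Fuchsian* if its components are incompressible with quasiconvex groups. By Thurston and Bonahon, a connected incompressible surface is quasi-Fuchsian unless its complement consists of $I$-bundles. The components of the preimage of a quasi-Fuchsian surface in $\mathbb H^3$ are its *walls*. They are locally finite and uniformly quasiconvex. A wall $\sigma$ has stabilizer $H_\sigma$ and limit circle $\Lambda(\sigma)$, which bounds open discs $D^\pm(\sigma)$ on its positive and negative sides.

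Flows are continuous. The lifted orbits of a quasigeodesic flow are uniform quasigeodesics [Ca], so their endpoints $e^-,e^+\in S^2$ vary continuously. Such a flow *respects* a surface if there is no wall $\sigma$ and orbit with $e^-\in D^+(\sigma)$ and $e^+\in D^-(\sigma)$.

**Theorem 2.1** (Frankel–Landry [FL, Theorem 1.1]). *If $\Phi$ is a quasigeodesic flow on $M$, there are a quasigeodesic pseudo-Anosov flow $\Psi$, a closed $\Phi$-invariant set $M'$, and a surjection $M'\to M$, homotopic to the inclusion, taking oriented $\Phi$-orbits monotonically to oriented $\Psi$-orbits.*

We call $\Psi$ a *straightening* of $\Phi$. We use only the consequence that each lifted $\Psi$-orbit has the same ordered endpoints as some lifted $\Phi$-orbit.

Let $\Psi$ be quasigeodesic and pseudo-Anosov. We use the standard theory of its orbit plane $\mathcal O$; see [BM]. Since $M$ is atoroidal, $\Psi$ is transitive and periodic points are dense. Leaves in $\mathcal O$ are properly embedded and have trivial or cyclic stabilizers. The map $e^+$ is constant on stable leaves, and $e^-$ is constant on unstable leaves.

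**Lemma 2.2.** *If $H$ is quasiconvex and $\Lambda(H)\ne S^2$, then $(e^\pm)^{-1}\Lambda(H)$ is nowhere dense.*

*Proof.* Let $Z$ be the interior of $(e^+)^{-1}\Lambda(H)$. Suppose $Z$ meets the interior of a rectangle $Q$, and take a periodic point $p$ of $Z$ there. A nontrivial element of $H$ fixes $p$. It preserves $Z$, so $Z$ contains the whole unstable leaf of $p$. Since $e^+$ is constant on stable leaves, $\operatorname{int}Q\subset Z$.

The nonsingular points form a connected dense set. So $Z\neq\emptyset$ would give $e^+(\mathcal O)\subset\Lambda(H)$, contradicting minimality of $\Gamma$ on $S^2$. The case of $e^-$ is symmetric. ∎

Call a point *generic* if its leaves are nonsingular and its endpoints avoid the limit circles of all walls under discussion. Generic points are residual.

**Lemma 2.3.** *For $g\neq1$, only finitely many orbits have both endpoints in $\operatorname{Fix}(g)$, and each is preserved by a power of $g$.*

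*Proof.* Fix an ordering of the two endpoints. The corresponding orbits form a compact $g$-invariant set $Z\subset\mathcal O$, closed under the local product in any rectangle.

Suppose $z\in Z$ is fixed by a power of $g$. No other point on a leaf of $z$ lies in $Z$, since its $g$-orbit would be unbounded. So no rectangle containing $z$ contains another point of $Z$, and $z$ is isolated in $Z$.

Now let $q\in Z$, and let $z$ be a subsequential limit of $(g^nq)$. If $z$ is singular, it is fixed by a power of $g$. Otherwise the closing lemma [BM] gives points arbitrarily near $z$ fixed by powers of $g$. These lie in $Z$, so they equal $z$. In both cases $z$ is isolated, so $g^nq=z$ for some $n$. Thus all points of $Z$ are periodic and isolated. ∎

Now let a minimal dynamic blowup $\Psi^\sharp$ be transverse to a quasi-Fuchsian surface $S$. It has the same endpoint pairs as $\Psi$. Its orbit plane $\mathcal O^\sharp$ is obtained by replacing some singular points by finite trees. A *slice* is a properly embedded line in a leaf. A *half-leaf* is a component of a periodic leaf minus its periodic points.

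Each wall $\sigma$ projects homeomorphically to an open set $\Omega(\sigma)\subset\mathcal O^\sharp$, its *shadow*. We often identify the two. We use two facts from [Fe09, §4] and [LMT, §7].

- The complement of $\Omega(\sigma)$ is a locally finite disjoint union of closed half-planes, each bounded by a slice.
- If such a slice contains periodic points, exactly one half-leaf issuing from it meets $\Omega(\sigma)$.

If a generic point $p$ is not in $\Omega(\sigma)$, its endpoints lie in the same disc $D^\pm(\sigma)$. Consequently **one of the two leaves through $p$ misses $\Omega(\sigma)$.**

**Lemma 2.4.** *Let $\sigma,\sigma'$ be walls of $S$.*

1. *Every slice meets $\Omega(\sigma)$ in a connected set. A half-leaf preserved by a nontrivial element of $H_\sigma$ is contained in $\Omega(\sigma)$ or disjoint from it.*
2. *If $\Omega(\sigma)\cap\Omega(\sigma')$ is nonempty, it is a plane. If it is empty, $H_\sigma\cap H_{\sigma'}$ is trivial or cyclic.*

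*Proof.* (1) A slice that leaves the shadow can return only through the same frontier slice. If it leaves at a nonsingular point, it crosses that slice and never meets it again. Otherwise leaving and returning would use two half-leaves meeting the shadow. The second assertion follows because the element acts on the half-leaf as a translation.

(2) Join two points of the intersection by a path in $\Omega(\sigma)$. By (1), each excursion into a complementary half-plane of $\Omega(\sigma')$ can be replaced, within $\Omega(\sigma)$, by a path just outside that half-plane. So the intersection is connected. It is simply connected because both shadows are. If it is empty, $H_\sigma\cap H_{\sigma'}$ preserves the frontier slice of $\Omega(\sigma)$ facing $\Omega(\sigma')$. ∎

The next lemma is a variant of results of Cooper–Long–Reid [CLR] and Fenley [Fe99]. A *multicurve* is a finite disjoint union of essential simple closed curves, with parallel components allowed.

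**Lemma 2.5.** *The set $\{y\in\sigma:e^+(y)\in\Lambda(\sigma)\}$ is the preimage of a multicurve in $\sigma/H_\sigma$. Each of its lines is a half-leaf, on which $e^+$ is constantly one endpoint of that line. The same holds for $e^-$.*

*Proof.* Put $H=H_\sigma$. First consider an orbit $q$ that misses $\sigma$ and has both endpoints in $\Lambda(\sigma)$. It lies uniformly near $\sigma$. So each point $y$ on it is moved into a fixed compact set by some $h_y\in H$.

Let $m$ be the frontier slice bounding the half-plane that contains $q$. The slices $h_ym$ meet a fixed compact subset of $\mathcal O^\sharp$, so they belong to a finite list independent of $q$. Hence the $h_y$ lie in finitely many cosets of $\operatorname{Stab}_H(m)$. This group is therefore infinite cyclic, and it fixes the endpoints of $q$. By Lemma 2.3, all such orbits blow down to finitely many closed $\Psi$-orbits in $\mathbb H^3/H$.

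If $y\in\sigma$ and $e^+(y)\in\Lambda(\sigma)$, its forward orbit is precompact in $\mathbb H^3/H$ and accumulates only on orbits of this kind. After blowing down, it therefore lies in the stable leaf of one of those closed orbits.

Since $H$ acts freely on $\sigma$, the point $y$ lies in a half-leaf with nontrivial stabilizer in $H$. By Lemma 2.4 the whole half-leaf lies in $\Omega(\sigma)$. These half-leaves are disjoint, finite in number modulo $H$, and cocompact under their stabilizers. ∎

## 3. Proof of Theorem B

An almost transverse surface is clearly respected. Conversely, suppose $\Psi$ respects $S$. Assume first that no two components of $S$ are parallel. Let $T$ be the tree dual to the walls, with edges directed by the coorientation.

Take a veering triangulation associated to $\Psi$, on the complement of a finite set $\kappa_s$ of closed orbits. We recall what we need from [LMT, §§2–5] and [LMT1].

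- Each lifted tetrahedron $t$ has an associated rectangle $Q_t\subset\mathcal O$, equivariantly.
- If $t'$ is directly above $t$ across a face, every unstable leaf meeting $\operatorname{int}Q_t$ meets $\operatorname{int}Q_{t'}$.
- Suppose a surface is carried by the 2-skeleton outside tubes around $\kappa_s$, and meets the tubes in meridian discs and annuli. Then it is taut, and almost transverse up to isotopy [LMT, Theorem E].

We map tetrahedra monotonically to $T$. Zung [Zu] uses a related monotone assignment for foliations already known to be transverse.

Put $E^\pm(t)=e^\pm(\operatorname{int}Q_t)$. Every pair in $E^-(t)\times E^+(t)$ is the endpoint pair of an orbit. By Lemma 2.2, neither set is a single point or lies in a limit circle. Say that $t$ is *above* $\sigma$ if $E^-(t)$ meets $D^+(\sigma)$, and *below* $\sigma$ otherwise. Since $\Psi$ respects $S$,

$$t\text{ above }\sigma\Rightarrow E^+(t)\subset\overline{D^+(\sigma)},\qquad t\text{ below }\sigma\Rightarrow E^-(t)\subset\overline{D^-(\sigma)}.$$

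Thus $t$ selects a side of every wall.

No two selected sides are disjoint. If both were positive sides, $E^+(t)$ would lie in a limit circle. If both were negative, $E^-(t)$ would. In the mixed case, $E^-(t)$ would meet one open disc while lying in the closure of a disjoint one.

For all but finitely many walls, the disc facing away from a fixed basepoint is too small for its closure to contain either $E^\pm(t)$. For these walls $t$ selects the side of the basepoint. So the selections determine a vertex $v(t)$ of $T$, equivariantly.

If $t'$ is directly above $t$, then $E^-(t)\subset E^-(t')$, so the path from $v(t)$ to $v(t')$ is directed. Over their common face, place one sheet for each edge of this path, in order. The two fans at an edge of the triangulation give directed paths in $T$ with the same ends, hence the same path. So the sheets form a carried surface outside the tubes. Its lifted components are labelled by edges of $T$.

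Its boundary curves on a tube are essential, since the boundary train track has only bigon regions. If they are meridians, cap them with discs.

Otherwise they lift to finitely many lines on a lifted tube, and a meridian reads off a closed edge path in $T$. The stabilizer of the tube preserves the finite image of this path and inverts no edge, so it fixes a vertex of the image. Pair each traversal of an edge away from this vertex with the next traversal of the same edge. This pairing is invariant and noncrossing. It joins lines with the same label and opposite coorientations along the meridian. So it caps the boundary curves by disjoint annuli.

We obtain a taut surface $S'$ that is almost transverse up to isotopy. Each wall $\sigma$ of $S$ labels some wall $\sigma'$ of $S'$, since there are tetrahedra both above and below $\sigma$. Then $H_{\sigma'}\le H_\sigma$. The corresponding component of $S'$ embeds incompressibly in $\mathbb H^3/H_\sigma\cong(\sigma/H_\sigma)\times\mathbb R$. So the two groups are equal and the two components are isotopic [Wa]. Their coorientations agree, because some generic orbit crosses $\sigma'$ positively and $\Psi$ respects $S$. Hence $S$ is isotopic to a union of components of $S'$.

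Finally, the same coorientation argument shows that parallel components of a respected surface are coherently cooriented. They can be restored by pushing along the flow. ∎

## 4. Tame flows and gluing

From now on, *sutured manifolds* are taut, have only annular sutures, and have no closed component and no $\mathbb Z^2$ in any fundamental group. Each component then meets both $R_-$ and $R_+$. By Thurston's hyperbolization and covering theorems, its group is word-hyperbolic and all finitely generated subgroups are quasiconvex. Cutting or gluing along product annuli preserves tautness [Ga, Lemma 3.12].

Consider a flow on a sutured manifold $G$ that enters along $R_-$, exits along $R_+$, and is a product on the suture annuli. Call it **tame** if the following hold in the universal cover of each component.

- **(T1)** Orbits are uniform quasigeodesics.
- **(T2)** There is a multicurve $K_-\subset\operatorname{int}R_-$ with this property. A point on a component $\rho$ of $\widetilde R_-$ has an infinite forward orbit converging to a point of $\Lambda(\rho)$ exactly when it lies on a lift of $K_-$. The limit is then an endpoint of that lift. There is a multicurve $K_+\subset\operatorname{int}R_+$ with the same property for backward orbits.
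- **(T3)** For components $\rho_\pm$ of $\widetilde R_\pm$, the set $U(\rho_-,\rho_+)$ of points of $\rho_-$ that flow to $\rho_+$ is connected or empty.

Product flows are tame. Let $U\subset R_-$ be the open set of points that flow to $R_+$, and let $f:U\to R_+$ be the transit map.

**Lemma 4.1.** *Suppose $G$ is cut into pieces by disjoint $\pi_1$-injective annuli, each a union of orbits from $R_-$ to $R_+$. The flow on $G$ is tame if and only if it is tame on every piece.*

*Proof.* The universal cover is a tree of quasiconvex pieces, which handles (T1). A component $\sigma$ of $\widetilde R_\pm$ meets a piece in at most one component $\rho$. The limit sets of $\sigma$ and that piece then meet in $\Lambda(\rho)$. This handles (T2), since the curves $K_\pm$ avoid the annuli.

For (T3), the pieces meeting both $\sigma_-$ and $\sigma_+$ form a subtree. The bottom line of each strip between two such pieces lies in $U(\sigma_-,\sigma_+)$. So connectedness in the pieces gives connectedness in $G$. Conversely, a path in $U(\sigma_-,\sigma_+)$ that leaves a piece returns through the same line, and can be shortcut along it. ∎

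Let $S\subset M$ be quasi-Fuchsian, and suppose the sutured manifold $N$ obtained by cutting along $S$ has a tame flow. Let $h_0:R_+\to R_-$ be the gluing map. Any $h$ isotopic to $h_0$ gives a flow $\Phi_h$ on $M$ transverse to $S$. Call a lifted orbit *bad* if it meets only finitely many walls and its two endpoints coincide.

**Lemma 4.2** (compare [FM]). *If $\Phi_h$ has no bad orbit, it is quasigeodesic.*

*Proof.* We first show that, for each $n$, orbit segments whose interiors meet at most $n$ walls are uniform quasigeodesics. For $n=0$ this is (T1). For $n>0$, split a segment at a crossing point $y$. Both halves are uniform quasigeodesics by induction, so it suffices to bound the Gromov product of the ends at $y$. If it were unbounded, translating $y$ into a compact set and taking a limit would give a bad orbit.

Every wall crossed by a segment separates its ends. So for each $r$ there is a bound $\tau(r)$ on the duration of a segment whose ends are within distance $r$.

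Next, there is $n_0$ such that two geodesic segments meeting $n_0$ common walls come within distance 1. Indeed, if they do not, every wall meeting both passes uniformly near the midpoint of a shortest arc between them.

Let $\gamma$ be any orbit segment, and $\beta$ the geodesic with the same ends. Each subsegment crossing exactly $n_0$ walls is a uniform quasigeodesic, so it passes uniformly near $\beta$. Thus points near $\beta$ cut $\gamma$ into pieces crossing at most $2n_0$ walls. Hence $\gamma$ lies within a uniform distance $r$ of $\beta$.

Cover this neighbourhood by at most $|\beta|+1$ balls of radius $r+1$. The duration of $\gamma$ is then at most $(|\beta|+1)\,\tau(2r+2)$. ∎

Suppose a bad orbit has endpoint $\xi$ and crosses walls $\sigma_1,\dots,\sigma_n$ at $y_1,\dots,y_n$. Then $n\ge1$ by (T1), and $\xi$ lies in every $\Lambda(\sigma_i)$. So by (T2),

$$y_1\text{ lies on a lift of }K_+\text{ and }y_n\text{ on a lift of }K_-,\text{ both with endpoint }\xi.\tag{4.1}$$

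**Lemma 4.3.** *Let $\mathbf b\subset U$ be a multicurve, let $\mathbf t=f(\mathbf b)$, and suppose $h_0(\mathbf t)\cap\mathbf b=\emptyset$. There is $h$ isotopic to $h_0$ such that $\Phi_h$ is quasigeodesic and $h|_{\mathbf t}$ is isotopic to $h_0|_{\mathbf t}$ in $R_-\setminus\mathbf b$.*

*Proof.* Each $U(\sigma,\sigma')$ is simply connected. Indeed, a simple loop in it sweeps out a tube, which together with discs in $\sigma$ and $\sigma'$ bounds a compact region, and by (T1) no orbit is trapped there.

So $U$ is an essential subsurface. Choose a compact essential subsurface $J\subset U$, with $\mathbf b$ in its interior, into which every essential curve of $U$ is isotopic. Call a curve *passable* if it is isotopic into $J$. We have:

$(*)$ If an orbit of $N$ joins $\sigma$ to $\sigma'$, and a lift in $\sigma$ of a curve $\alpha$ has an endpoint in $\Lambda(\sigma')$, then $\alpha$ is passable.

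This holds because a power of $\alpha$ preserves the connected set $U(\sigma,\sigma')$.

Let $\mathcal U_0$ be the set of isotopy classes in $h_0(K_+)$. Let $\mathcal U_{i+1}$ consist of $\mathcal U_0$ and the classes $h_0f(c)$, for curves $c\subset J$ with class in $\mathcal U_i$. Inductively the classes in $\mathcal U_i$ are pairwise disjoint, since $f$ embeds $J$ in $R_+\setminus K_+$. So this increasing sequence stabilizes at a finite set $\mathcal U$.

Represent $\mathcal U$ by a multicurve $B$ as follows. A class containing components of $\mathbf b$ is represented by exactly those components. Every other class is represented by one curve, in minimal position with $K_-\cup\partial J\cup\mathbf b$, and lying in $\operatorname{int}J$ if it is passable.

Let $\hat B$ be a thin annular neighbourhood of $B$. No component of $\hat B$ meets a parallel component of $K_-$. Let $B^\circ$ and $\hat B^\circ\subset J$ be the passable parts, and put $A=K_+\cup f(B^\circ)$. Then $A$ is a multicurve, in minimal position with $\mathbf t$ apart from shared components. All classes of $h_0(A)$ lie in $\mathcal U$.

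Isotope $h_0(\mathbf t)$ in $R_-\setminus\mathbf b$ to a multicurve $\mathbf t'$ in minimal position with $B$, whose components parallel to $B$ lie in $\hat B$. This is possible because $\hat B$ contains both sides of each component of $\mathbf b$ with class in $\mathcal U$. Choose a copy $A'\subset\operatorname{int}\hat B$ of $h_0(A)$ in minimal position with $\mathbf t'$. Do this so that, in each isotopy class, the curves of $A'\cup\mathbf t'$ have the same order and coincidences as those of $h_0(A\cup\mathbf t)$.

By uniqueness of minimal position for two multicurves, there is $h$ isotopic to $h_0$ taking $(A,\mathbf t)$ to $(A',\mathbf t')$. Precompose $h$ with a map that preserves $\mathbf t$ and $K_+$ and squeezes the annuli $f(\hat B^\circ)$ towards their cores. This gives

$$h\big(K_+\cup f(\hat B^\circ)\big)\subset\hat B .$$

Suppose there were a bad orbit. By (4.1), $y_1$ lies in a lift of $\hat B$ with endpoint $\xi$. By $(*)$ and the displayed inclusion, so does each later $y_i$. Then $y_n$ lies in a component of $\hat B$ and on a parallel component of $K_-$, a contradiction. Now apply Lemma 4.2. ∎

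## 5. Existence of tame flows

**Theorem 5.1.** *Every sutured manifold, in the sense of §4, carries a tame flow.*

*Proof.* By [Ga, Theorem 4.2], a finite sequence of taut decompositions reduces $G$ to a product. The decomposing surfaces are incompressible, and their boundary curves lying in $R_\pm$ are essential. We induct on the length of the sequence. We may assume $G$ is connected and not a product. Let $\Sigma_1$ be the first surface and $G_1$ the result, which has a tame flow.

*Step 1: removing the sutures.* If $\partial\Sigma_1$ contains cores of suture annuli, push them into $R_+$; this does not change $G_1$. Since the sutures bound $R_+$, the arcs in which $\Sigma_1$ crosses them can be matched in pairs of opposite sign.

Glue a product $P\times I$ to all the sutures, and extend $\Sigma_1$ by disjoint vertical rectangles joining matched arcs. Choose $P$ so that, after cutting along these rectangles, the base is connected and has genus at least 2. If $G$ has no sutures, take $P=\emptyset$.

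We obtain a sutured manifold $N$ with closed $R_\pm$, and a surface $\Sigma\subset N$ with essential boundary curves. There is no $\mathbb Z^2$ in $\pi_1N$, because the boundary subgroups of $\pi_1P$ form a malnormal family. Also $N$ is not an $I$-bundle, since $G$ is not a product.

Let $N_1$ be the result of decomposing $N$ along $\Sigma$. It is obtained from the non-ball components of $G_1$ by attaching products along $\pi_1$-injective annuli. These products consist of collars of the sutures of $G_1$, the cut-open $P\times I$, and the ball components. By Lemma 4.1, $N_1$ has a tame flow.

*Step 2: a twisted double.* We use the doubling idea of [LMT2]. Let $\bar N$ be the mirror image of $N$, with $R_\pm$ interchanged. Form

$$D=N\cup(\partial N\times[0,1])\cup_\theta\bar N .$$

On each boundary component take $\theta=\iota\psi^n$, where $\iota$ is hyperelliptic and $\psi$ is a pseudo-Anosov map acting trivially on homology. Thus $\theta$ acts as $-1$ on $H^1$.

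The boundary curves of essential annuli of $N$ lie in a proper essential subsurface of each boundary component. So they form a bounded set in each curve graph. For large $n$, $\theta$ moves these sets off themselves [MM]. Then $D$ is Haken and atoroidal, hence hyperbolic. Let $Y_i=\partial N\times\{i\}$ for $i=0,1$, cooriented as $R_\pm(N)$. These surfaces are quasi-Fuchsian.

Let $\bar\Sigma\subset\bar N$ be the copy of $\Sigma$ with reversed coorientation. The curves $\partial\Sigma$ and $\theta^{-1}(\partial\bar\Sigma)$ are the regular zero sets of homotopic maps $a_0,a_1:\partial N\to\mathbb R/\mathbb Z$. Lift $a_1-a_0$ to a real function $b$, positive on $R_+(N)$ and negative on $R_-(N)$.

The surface $\{a_0+tb=0\}\subset\partial N\times[0,1]$ is transverse to the intervals, in the direction given by the coorientation of the $Y_i$. It therefore decomposes the collar into products. It joins $\Sigma$ and $\bar\Sigma$ into a closed surface $Z$.

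*Step 3: a flow on $D$.* Let $S$ be the oriented cut-and-paste sum of $Z$ and $Y_0\cup Y_1$. The complement of $S$ is assembled from $N_1$, a time-reversed copy of $N_1$, and products. These are glued along $\pi_1$-injective product annuli, one for each curve of $Z\cap(Y_0\cup Y_1)$. So $S$ is incompressible, and by Lemma 4.1 its complement has a tame flow tangent to these annuli. Their bottom curves $\mathbf b$ and top curves $\mathbf t$ are disjoint in $S$.

If all pieces are products, use product flows. Then $S$ is a cross-section, and the flow on $D$ is quasigeodesic [Ze]. Otherwise $S$ is quasi-Fuchsian. Lemma 4.3 then gives a quasigeodesic flow on $D$ without changing the arrangement of $\mathbf b\cup\mathbf t$.

In both cases $Y_0$ is isotopic to a union of subsurfaces of $S$ and tangent annuli. A dense set of orbits misses the annuli and crosses this union only positively. So the flow respects $Y_0$, and so does its straightening. By Theorem B we may take $Y_0$ transverse to a blowup of the straightened flow.

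*Step 4: restricting to $G$.* The restriction of this blowup to $N$ satisfies (T1), and it satisfies (T3) by Lemma 2.4.

For (T2), consider one of the lines in Lemma 2.5, with forward endpoint $\xi$. If one of its orbits leaves $N$ through a wall $\sigma'$, then $\xi\in\Lambda(\sigma')$. So a nontrivial element of $H_{\sigma'}$ preserves the line, and by Lemma 2.4 all its orbits leave. The remaining lines project to $K_-$. The case of $K_+$ is symmetric. Thus the flow on $N$ is tame.

If $P\neq\emptyset$, the noncyclic group $\pi_1P$ preserves the walls below and above a lift of $P\times I$. By Lemma 2.4 their shadows meet in an invariant plane. So $P\times\{0\}$ can be isotoped into the corresponding component of $U$. Its flow saturation is a product homotopic, and hence isotopic [Jo], to $P\times I$. The complement is a copy of $G$, and its flow is tame by Lemma 4.1. ∎

## 6. A local-to-global principle

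In this section $\Psi$ is quasigeodesic and pseudo-Anosov, and $\Psi^\sharp$ is transverse to a quasi-Fuchsian surface $S$.

For a 1-cycle in $S^2$ and an orbit $p$ whose endpoints avoid it, take the intersection number of the cycle with a path from $e^-(p)$ to $e^+(p)$. This is locally constant in $p$. It equals the intersection number of the orbit with any proper surface spanning the cycle. For $\Lambda(\sigma)$ we denote it by $n_\sigma(p)$. At generic points, $n_\sigma$ is the indicator function of $\Omega(\sigma)$.

Suppose $\Lambda(\sigma)$ contains $\operatorname{Fix}(g)$. The oriented axis of $g$ divides $\sigma$ into left and right half-planes, and divides $\Lambda(\sigma)$ into arcs $L(\sigma)$ and $R(\sigma)$. For two such walls, the cycle $L(\sigma)+R(\sigma')$ is a **hybrid**. We denote its intersection function by $n_{\sigma,\sigma'}$, suppressing $g$. The hybrid is *nonnegative* if $n_{\sigma,\sigma'}\geq0$ at all generic points. We freely replace $g$ by a positive power.

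We will use the following fact about the plane.

**(L)** Two proper lines that coincide, or cross exactly once, cannot be separated outside a compact set by a third proper line.

**Lemma 6.1.** *If $\Omega(\sigma)\cap\Omega(\sigma')\ne\emptyset$, it contains a $g$-invariant line $\ell$ that is properly embedded in $\mathcal O^\sharp$. We have $n_{\sigma,\sigma'}=n_\sigma$ on the closed left side of $\ell$, and $n_{\sigma,\sigma'}=n_{\sigma'}$ on its closed right side. In particular the hybrid is nonnegative.*

*Proof.* By Lemma 2.5, the points of $\sigma$ with an endpoint in $\operatorname{Fix}(g)$ form finitely many half-leaves, which we may assume $g$-invariant. They are disjoint, since $g$ would fix a crossing point. Each is contained in $\Omega(\sigma')$ or disjoint from it. So the open annulus $(\Omega(\sigma)\cap\Omega(\sigma'))/\langle g\rangle$ has a core avoiding them. Let $\ell$ be its lift.

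Along either end of $\ell$, both $e^+$ and $e^-$ converge to the same fixed point of $g$. So $\ell$ is proper. The hybrid is spanned by the part of $\sigma$ left of $\ell$, the part of $\sigma'$ right of $\ell$, and the flow strip between the two copies of $\ell$. The formula follows. ∎

**Lemma 6.2.** *Suppose $p\in\Omega(\sigma)$ is generic and $n_{\sigma,\sigma'}(p)\le0$. Then for one leaf $\lambda$ through $p$, the line $\lambda\cap\sigma$ lies in a bounded neighbourhood of the right half-plane of $\sigma$.*

*Proof.* If the shadows meet, Lemma 6.1 shows that $p$ is right of $\ell$ and outside $\Omega(\sigma')$. One leaf through $p$ misses $\Omega(\sigma')$, and hence misses $\ell$.

Suppose the shadows are disjoint. Then $\Lambda(\sigma)\cap\Lambda(\sigma')=\operatorname{Fix}(g)$ by Lemma 2.4. The four arcs cut $S^2$ into four sectors, and the hybrid is a Jordan curve $W$.

Let $X\subset\sigma$ be the connected set of points far to the left of the axis. By Lemma 2.5, $e^+(X)$ avoids $\operatorname{Fix}(g)$. It lies in $\overline{D^+(\sigma)}$. It also lies in the closed disc of $\sigma'$ facing $\sigma$, because these orbits miss $\sigma'$. Being connected, it lies in a single closed sector of $\overline{D^+(\sigma)}$.

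Translating a generic point by $H_\sigma$ shows that $e^+(X)$ accumulates on the interior of $L(\sigma)$. So this is the sector on the positive side of $L(\sigma)$, and $e^+(X)\subset\overline{D^+(W)}$. Similarly $e^-(X)\subset\overline{D^-(W)}$.

The hypothesis says that $e^+(p)\in D^-(W)$ or $e^-(p)\in D^+(W)$. So the stable or the unstable leaf of $p$ misses $X$. ∎

**Lemma 6.3.** *Suppose the limit circles of $\sigma,\sigma_1,\sigma'$ contain $\operatorname{Fix}(g)$, and $\Lambda(\sigma_1)$ meets the interior of $L(\sigma)$. If $n_{\sigma_1,\sigma'}\ge0$, then $n_{\sigma,\sigma'}\ge0$.*

*Proof.* The group $H_\sigma\cap H_{\sigma_1}$ is not cyclic, so the shadows of $\sigma$ and $\sigma_1$ meet. Let $\ell$ be their line from Lemma 6.1. We have

$$n_{\sigma,\sigma'}=n_{\sigma,\sigma_1}+n_{\sigma_1,\sigma'}-n_{\sigma_1}.$$

If this is negative at a generic $p$, then $p\in\Omega(\sigma_1)$ and the first two terms vanish. By Lemma 6.2, some leaf $\lambda$ through $p$ meets $\sigma_1$ within bounded distance of its right half-plane. By Lemma 6.1, $p$ is left of $\ell$ and outside $\Omega(\sigma)$. So some leaf $\lambda'$ through $p$ misses $\Omega(\sigma)$.

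Choose an element of $H_\sigma\cap H_{\sigma_1}$ with attracting fixed point in the interior of $L(\sigma)$. Iterating it on a path gives a ray $\delta\subset\Omega(\sigma)\cap\Omega(\sigma_1)$ that leaves $\ell$ to the left and converges to that point.

The leaf $\lambda'$ misses $\ell$ and all the rays $g^j\delta$. So $\lambda'\cap\sigma_1$ lies left of $\ell$, and meets each bounded neighbourhood of $\ell$ in a bounded set. Together with the position of $\lambda$, this contradicts (L) in $\sigma_1$. ∎

Call a connected quasi-Fuchsian surface $Y$ a **patchwork** of $S$ if it has the following structure. Disjoint essential annuli cut $Y$ into pieces of negative Euler characteristic. The inclusion of $Y$ is homotopic to a map taking each piece, by an orientation-preserving homeomorphism, onto an essential subsurface of $S$.

**Proposition 6.4.** *If all hybrids of walls of $S$ are nonnegative, then $\Psi$ respects every patchwork of $S$.*

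*Proof.* Lift the patchwork map to a proper map $\widetilde Y\to\mathbb H^3$. Let $\mathcal T$ be the tree whose vertices are the lifted pieces $P$ and whose edges are the lifted annuli $c$. Each $P$ lies in a wall $\sigma_P$.

Fix a generic orbit $p$ missing the boundaries of the pieces. It suffices to show that its intersection number $n$ with $\widetilde Y$ is nonnegative. We use the following notation.

- $i_P$ and $i_c$ are the intersection numbers of $p$ with $P$ and $c$.
- $v_P=n_{\sigma_P}(p)\in\{0,1\}$. Call $P$ *active* if $v_P=1$.
- $a(P,c)=1$ if $p$ crosses $\sigma_P$ in the half-plane that $c$ cuts off from $P$, and $a(P,c)=0$ otherwise.
- For an edge $c$ from $P$ to $P'$, orient its axis with $P$ on the left and put $w_c=n_{\sigma_P,\sigma_{P'}}(p)\ge0$.

Then

$$v_P=i_P+\sum_ca(P,c),\qquad w_c=\big(v_P-a(P,c)\big)+i_c+\big(v_{P'}-a(P',c)\big).\tag{6.1}$$

By Lemma 6.1, $w_c=1$ when both ends of $c$ are active. An *exit* is an edge with one active end and $w_c=0$.

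Consider an oriented path of active vertices. Lemma 6.1 assigns a proper line $\ell_i$ to its $i$th edge. Let $F_i\subset\mathcal O^\sharp$ be the open forward side of $\ell_i$. We claim

$$F_j\setminus F_i\text{ is relatively compact for }i<j.\tag{6.2}$$

It suffices to take $j=i+1$. The two lines then lie in one wall, at bounded distance from distinct boundary lines of one piece. The corresponding half-planes have disjoint ideal arcs, so the part of $F_{i+1}\setminus F_i$ in that shadow has compact closure in the shadow. If $F_{i+1}\setminus F_i$ met a complementary half-plane of the shadow, it would contain a neighbourhood of that half-plane, which is impossible. This proves (6.2).

*Claim 1: each component of the active subforest has at most one exit.*

Suppose it has two, joined by the active path $P_1,\dots,P_k$. Lemma 6.2 gives leaves $\lambda',\lambda$ through $p$. The line $\lambda'\cap\sigma_{P_1}$ lies within bounded distance of the half-plane beyond the first exit. Likewise $\lambda\cap\sigma_{P_k}$ lies within bounded distance of the half-plane beyond the second.

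If $k=1$, this contradicts (L) in $\sigma_{P_1}$. If $k>1$, both ends of $\lambda\cap\sigma_{P_k}$ lie in $F_{k-1}$. Since $\lambda$ meets this shadow in a connected set, both ends of $\lambda$ lie in $F_{k-1}$. By (6.2) they lie in $F_1$. Similarly, both ends of $\lambda'$ lie on the backward side of $\ell_1$. This contradicts (L) in $\mathcal O^\sharp$.

Now choose a finite subtree $\mathcal T_0$ containing every piece and strip that $p$ meets.

*Claim 2: if $c$ leaves $\mathcal T_0$ at $P$ and $a(P,c)=1$, then some path starting with $c$ runs through active vertices and ends with an exit.*

Let $P'$ be the other end of $c$. By (6.1), $w_c=v_{P'}-a(P',c)$. If $P'$ is inactive, $c$ is an exit. Otherwise $w_c=1$, so $a(P',c)=0$. Since $i_{P'}=0$, we get $a(P',c')=1$ for a further edge $c'$, and we continue.

Suppose this gives an infinite ray $P_1,P_2,\dots$. Each wall $\sigma_{P_i}$ meets both the orbit $p$ and the piece $P_i$. These pieces accumulate only on $\Lambda(\widetilde Y)$, which avoids $e^\pm(p)$. By quasiconvexity the walls all meet one compact set. So some wall $\sigma$ occurs infinitely often.

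At each occurrence, the next edge cuts off a half-plane of $\sigma$ containing the point $p\cap\sigma$. The boundaries of these half-planes leave every compact set. So the complements of their ideal arcs have diameters tending to zero.

On the other hand, for two such occurrences the set $F_j\setminus F_i$ contains no complementary half-plane of $\Omega(\sigma)$, by (6.2). It therefore has compact closure in $\sigma$, and the ideal arcs are decreasing. This contradiction proves Claim 2.

Summing (6.1) gives

$$n=\sum_{P\in\mathcal T_0}v_P+\sum_{c=PP'\subset\mathcal T_0}(w_c-v_P-v_{P'})-\sum_{c\text{ leaves }\mathcal T_0\text{ at }P}a(P,c).$$

The vertices and edges of each active component of $\mathcal T_0$ contribute $1$ in total. Every other negative term equals $-1$. It comes from an exit in $\mathcal T_0$, or by Claim 2 from an exit outside it, and distinct terms give distinct exits. By Claim 1 there is at most one such term for each active component. Hence $n\ge0$. ∎

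## 7. Maximal systems over a face

Let $F$ be a non-fibered top-dimensional face. Write $C=\mathbb R_{\ge0}F=\{\varepsilon=x\}$, where $\varepsilon\le x$ is linear. If a surface $\Sigma$ satisfies $\chi_-(\Sigma)\le\varepsilon[\Sigma]$, then each component of negative Euler characteristic is taut, with class in $C$. No such component is a fiber [Th], so it is quasi-Fuchsian.

Start with a taut surface whose class is interior to $C$, and discard parallel copies of components. By Haken finiteness, enlarge it to a maximal disjoint union $S$ of pairwise non-isotopic connected taut surfaces with classes in $C$. Then $S$ is taut and $[S]\in\operatorname{int}C$. Let $N$ be $M$ cut along $S$. Similar maximal systems are used by Agol and Zhang [AZ].

**Lemma 7.1.** *Every connected taut surface $Y$ with class in $C$ is a patchwork of $S$.*

*Proof.* For large $m$, the class $m[S]-[Y]$ lies in $C$. Represent it by a taut surface $Z_0$ meeting $S$ in essential curves. Let $Z$ be the oriented sum of $Z_0$ with $n$ copies of $S$ lying in a fixed collar. Then $\chi_-(Z)=\varepsilon[Z]$.

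For a surface $\Sigma$, let $u_\Sigma$ be an integer function on $\mathbb H^3\setminus\widetilde\Sigma$ that increases by one across $\widetilde\Sigma$. The function $u_Y+u_{Z_0}-mu_S$ is $\Gamma$-invariant, hence bounded. So outside the collars, $u_{Y+Z}-(m+n)u_S$ is bounded independently of $n$.

The function $u_{Y+Z}$ is constant along each side of a lifted component of the sum $Y+Z$. For large $n$, therefore, no such component crosses a collar. So the group of each component of $Y+Z$ is conjugate into the group of a component of $N$.

Surger $Z$ along innermost discs of $Y$ until all curves of $Y\cap Z$ are essential in $Y$, and discard spheres. This does not increase $\chi_-(Z)$. It changes $Y+Z$ by disc surgeries and removal of spheres, which preserves the statement about groups.

Now $Y+Z$ has no spheres, so $\chi_-(Y+Z)\le\varepsilon[Y+Z]$. Each component of negative Euler characteristic is thus taut with class in $C$, and can be isotoped off $S$. By maximality it is isotopic to a component of $S$. The coorientations agree because $C$ contains no line. The non-annular pieces of $Y\setminus Z$ are essential subsurfaces of these components, as required. ∎

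The characteristic submanifold of $N$ [JS, Jo] consists of solid tori and of $I$-bundles over surfaces of negative Euler characteristic. In a component of the preimage of $N$ it has the following standard properties.

- If two boundary walls have nontrivial common stabilizer, then that group preserves a lifted characteristic component meeting both.
- If at least three boundary walls contain $\operatorname{Fix}(g)$ in their limit sets, there is a lifted solid torus with the axis of $g$.
- A lifted solid torus is determined by its axis. It meets exactly those boundary walls whose limit sets contain the ends of that axis, in one strip each.

**Lemma 7.2.** *Each characteristic $I$-bundle is a product from $R_-$ to $R_+$. Each frontier annulus of a characteristic solid torus joins $R_-$ to $R_+$.*

*Proof.* Suppose an $I$-bundle $X$ had all its horizontal boundary in, say, $R_-$. The frontier of a regular neighbourhood of $R_-\cup X$ would be homologous to $S$ and have smaller $\chi_-$. This contradicts tautness.

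Suppose a frontier annulus $A$ of a solid torus $V$ had both boundary curves in $R_-$; the case of $R_+$ is the same. The frontier of a regular neighbourhood of $R_-\cup A$ is homologous to $S$ and has the same $\chi_-$. Let $S'$ be its component containing the copy of $A$ on the side away from $V$. Choose adjacent lifts $\widetilde V,\widetilde A,\widetilde S'$.

If $S'$ were a torus, an annulus of $R_-$ on the far side of $A$ would join the two curves of $\partial A$. This would give a second lift of $V$ with the same axis, which is impossible.

So $S'$ is taut with class in $C$. By maximality, $\widetilde S'$ is parallel to a boundary wall. That wall contains the ends of the axis in its limit set, so it meets $\widetilde V$. Hence it has points arbitrarily far from $\widetilde A$ on the side of $\widetilde V$. But $\widetilde S'$ lies entirely on the other side, a contradiction. ∎

Call the $I$-bundles, and the solid tori whose lifts meet just two walls, **blocks**. They are products from $R_-$ to $R_+$. Call the other solid tori **hubs**. A lifted hub meets $2k\ge4$ walls, with alternating signs.

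## 8. Proof of Theorem A

If $F$ is fibered, the suspension flow works, by [Fr], [Ze] and [LMT, Theorem A]. Otherwise let $S$ and $N$ be as in §7.

### A tame flow on $N$

Give each block its product flow.

On the cross-section of a hub, take a rotationally symmetric flow with a single $k$-pronged saddle. It enters along $R_-$, leaves along $R_+$, and is tangent to the frontier. Add unit speed along the core. This flow is tame. Its curves $K_-$ and $K_+$ are where the stable and unstable annuli of the core meet $R_-$ and $R_+$.

The directions of the cores are chosen as follows. No nontrivial element of $\Gamma$ is conjugate to its inverse, so we can orient all axes $\Gamma$-equivariantly. Direct each core by the orientation of its axis. This excludes the oppositely oriented parallel cores of Mosher's example [Mo92].

Give the remaining pieces of $N$ tame flows, using Theorem 5.1. By Lemma 4.1, these assemble into a tame flow on $N$.

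### The gluing map

Let $\alpha$ be an isotopy class of essential simple closed curves on $S$. Lift it to a wall, and consider the boundary walls of the region just above whose limit sets contain the ends of the lift. By §7 there are three cases.

- There is only one such wall.
- There are two. Then $\alpha$ *enters a block*, and it has a successor $\alpha^+$ on top of that block.
- There are more than two. Then $\alpha$ *enters a hub*.

Using the region below, define *leaves a block* and *leaves a hub* in the same way.

Let $\mathcal U$ be the smallest set of classes that is closed under successors and contains the curves of $K_+$ and the top boundary curves of all blocks. As in Lemma 4.3, its classes are pairwise disjoint, so it is finite.

For $\alpha\in\mathcal U$ choose disjoint representatives $b_\alpha\subset R_-$:

- If $\alpha$ enters a hub, take the stable curve of that hub.
- If $\alpha$ enters a block, take a curve interior to the bottom of the block.
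- Otherwise take a curve disjoint from the parallel components of $K_-$.

Choose also disjoint representatives $t_\alpha\subset R_+$:

- If $\alpha$ leaves a hub, take the unstable curve of that hub.
- If $\alpha=\beta^+$ with $\beta\in\mathcal U$, take $f(b_\beta)$.
- If $\alpha$ leaves a block and is not of this form, it is peripheral in the top of the block. Take an interior curve near the boundary.
- Otherwise $\alpha$ is a class of $K_+$. Take a nearby curve disjoint from $K_+$.

Let $\hat B_\alpha$ be a thin annulus about $b_\alpha$. Form the union of $K_+$, the curves $t_\alpha$, and the closures of $f(\hat B_\beta\setminus K_-)$ for all $\beta\in\mathcal U$ entering blocks or hubs. This is a disjoint union of curves and annuli, with classes in $\mathcal U$. Enclose those of class $\alpha$ in the interior of an annulus $\hat A_\alpha$, with these annuli disjoint. Choose $h$ isotopic to $h_0$ with

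$$h(\hat A_\alpha)=\hat B_\alpha,\qquad h(t_\alpha)=b_\alpha\qquad(\alpha\in\mathcal U),$$

and put $\Phi=\Phi_h$.

**The flow $\Phi$ is quasigeodesic.** Suppose there is a bad orbit, with notation as in (4.1). As in Lemma 4.3, every $y_i$ lies in a lift of some $\hat B_\alpha$ with endpoint $\xi$. The last point $y_n$ also lies on a parallel curve of $K_-$. That curve must be the stable curve $b_\alpha$ of a hub.

If $\beta$ enters a block or a hub, points of $\hat B_\beta\setminus b_\beta$ never flow to a curve $t_\alpha$. Working backwards, $y_1$ therefore lies on some $t_\alpha$. It also lies on $K_+$, so it lies on the unstable curve of a hub.

Thus the orbit runs from the backward end of one lifted core to the forward end of another. These cores have the same axis and the same direction, so the endpoints differ. Hence there is no bad orbit, and Lemma 4.2 applies.

Let $\Psi$ be a straightening of $\Phi$. It respects $S$. By Theorem B, an isotopic copy of $S$ is transverse to a blowup of $\Psi$, so §6 applies. We identify the walls of the two copies.

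### All hybrids are nonnegative for $\Psi$

Let $\sigma,\sigma'$ be walls whose limit sets contain $\operatorname{Fix}(g)$. Let $\sigma=\sigma_0,\sigma_1,\dots,\sigma_k=\sigma'$ list these walls and those separating them, in order. All their limit sets contain $\operatorname{Fix}(g)$. We induct on $k$; the case $k=0$ is trivial.

If $\Lambda(\sigma_1)$ meets the interior of $L(\sigma_0)$, apply Lemma 6.3 and induction. If $\Lambda(\sigma_{k-1})$ meets the interior of $R(\sigma_k)$, do the same with $g$ reversed. Assume neither happens.

Each step $\sigma_i,\sigma_{i+1}$ passes through a hub with the axis of $g$ if that region has one, and through a block otherwise. By our assumption, if the first or last step passes through a block, then $g$ is peripheral in that block.

We claim that on any wall of the sequence that is a top wall of a step, the axis of $g$ has class in $\mathcal U$. This is immediate for hub steps and for the first and last steps. For any other block step, its bottom wall is a top wall of the adjacent step. The claim follows by descending along the sequence and using closure under successors. In particular it applies to each of $\sigma_1,\dots,\sigma_{k-1}$.

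In each step we now choose a strip tangent to $\Phi$ joining its two walls. In a hub, use the two lifted stable or unstable annuli that join the core to those walls. In a block, use the vertical strip under the lift of $t_\alpha$.

At each intermediate wall, the strip below ends on a lift of $t_\alpha$, and the strip above begins on the corresponding lift of $b_\alpha$. These lines coincide after gluing. So we obtain one strip from $\sigma$ to $\sigma'$, tangent to $\Phi$ and at bounded distance from the axis.

The hybrid is spanned by this strip and two positively transverse half-planes. A dense set of $\Phi$-orbits misses the strip, so the intersection function is nonnegative for $\Phi$ wherever it is defined. Every endpoint pair of $\Psi$ is an endpoint pair of $\Phi$. So the hybrid is nonnegative for $\Psi$.

### Conclusion

Let $Y$ be any taut surface with class in $C$. Its components are taut with classes in $C$, so they are patchworks of $S$ by Lemma 7.1. By Proposition 6.4, $\Psi$ respects $Y$. By Theorem B, $Y$ is isotopic to a surface almost transverse to $\Psi$.

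It follows that $C\subset C(\Psi)$. Conversely, $x=-e_\Psi$ on the integral classes of $C(\Psi)$ ([Mo92]; [LMT, Lemma 5.2 and Theorem 6.1]). This closed convex cone has interior, so the equality holds on all of it. Therefore $-e_\Psi=\varepsilon$, and $C(\Psi)\subset\{x=\varepsilon\}=C$. Thus $\Psi_F=\Psi$ dynamically represents $F$. ∎
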